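\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\x}{\mathsf{x}}
\newcommand{\y}{\mathsf{y}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\def\P{\operatorname{\bf P}}
\def\E{\operatorname{\bf E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Explicit solutions in optimal stopping problems for planar Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a planar Brownian motion that is observed at a constant cost per unit of time, and is stopped in order to take one of finitely many actions with affine payoffs. We solve this problem for any number of actions and any payoffs. Starting from Dynkin's characterization, we show that for every convex Lipschitz reward the value function is the Moreau envelope of the solution of a Monge--Amp\`ere obstacle problem. For finitely many actions we then express the stopping boundaries and the value through the unique solution of a finite system. When the slopes of the payoffs lie in a lattice, the stopping regions are translates of the components of the complement of the amoeba of a Harnack curve. The solutions also describe discounted problems for general planar diffusions when the discount is large. The examples include an elementary optimal rule for every problem with three actions, the parallel search problem with two alternatives, and the best constants in two inequalities of Wald type.
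\end{abstract}

\section{Introduction and problem formulation}

Consider a standard planar Brownian motion $B$, and let $X_t=x+B_t$ under $\P_x$. Let $\mathcal T$ be the set of stopping times with finite mean. Given a convex Lipschitz reward $g\colon\R^2\to\R$ and a cost $c>0$, we look for a function $V$ and a stopping time $\tau^*\in\mathcal T$ with
\begin{equation}\label{eq:osp}
V(x)=\E_x\big(g(X_{\tau^*})-c\tau^*\big)=\sup_{\tau\in\mathcal T}\E_x\big(g(X_\tau)-c\tau\big).
\end{equation}
Our main concern is the choice among a finite set $A$ of \emph{actions}:
\begin{equation}\label{eq:reward}
g(x)=\max_{j\in A}\ell_j(x),\qquad \ell_j(x)=a_j\cdot x+b_j .
\end{equation}
The slopes $a_j$ are distinct, and their convex hull $P$ has non-empty interior $P^\circ$; otherwise the problem is one-dimensional. A non-degenerate covariance matrix can be absorbed in the slopes. Dividing $g$ by $2c$, we take $c=1/2$ unless $c$ is displayed.

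For one-dimensional diffusions there are general methods that produce explicit solutions. They rest on Dynkin's description of the value as a least excessive majorant \cite{dynkin}, and were developed by Salminen \cite{salminen} and by Dayanik and Karatzas \cite{dk}, among others. Crocce and Mordecki \cite{cm} use Riesz's representation to reduce a one-sided problem to a single equation for the threshold. In \cite{cm2} they obtain finitely many equations for stopping regions with several components.

In higher dimension the unknown is a curve or a surface, and explicit solutions are scarce unless a symmetry reduces the problem to the line; see the introduction of Christensen, Crocce, Mordecki and Salminen \cite{ccms}. The formula proposed by Hu and {\O}ksendal \cite{ho} for an investment problem, for instance, turned out to hold only in degenerate cases \cite{ci}. The available methods characterize the boundary by nonlinear integral equations, which are then solved numerically \cite{ccms,cs,epz}. Problem \eqref{eq:osp}--\eqref{eq:reward} is a basic example. With two actions it is the search model solved by Branco, Sun and Villas-Boas \cite{bsv}. With $g(x)=\max(x_1,x_2,0)$ it is the planar parallel search problem of Ke, Tang, Villas-Boas and Zhang \cite{ktvz}, who prove that the boundary is star-shaped and find its asymptotics.

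In this paper we solve \eqref{eq:osp} for all rewards \eqref{eq:reward}. As on the line, the answer is a formula with finitely many constants, and these are the unique solution of an explicit system. For three actions no constant is left: it is optimal to stop and take action $k$ as soon as
\begin{equation}\label{eq:three}
\sum_{j\ne k}\exp\left\{\frac{\pi c}{|P|}\left(\ell_j(X_t)-\ell_k(X_t)+\frac{|a_j-a_k|^2}{4c}\right)\right\}\le1,
\end{equation}
where $|P|$ is the area of the triangle $P$. The reason behind such formulas is that \eqref{eq:osp} is equivalent to an obstacle problem for the equation $\det\nabla^2N=1$. Up to scaling, this is the equation of the free energy of planar dimer models \cite{kos}. The equivalence uses dimension two, zero drift and a linear cost. For discounted problems we obtain a limit theorem, not an exact solution.

Several of our tools come from other fields. The change of variables between the Laplace and Monge--Amp\`ere equations goes back to Lewy \cite{lewy} and J\"orgens \cite{jorgens}, and conformal maps are classical in planar free boundary problems \cite{richardson}. Harmonic maps onto polygons were studied by Sheil-Small \cite{ss}. Astala, Duse, Prause and Zhong \cite{adpz} use them, on circle domains, to represent solutions of the Monge--Amp\`ere equation in a polygon. Amoebas and Harnack curves are treated in \cite{pr,mr,ko}; the last paper contains the parametrization of Harnack curves, to which our system corresponds in the lattice case. The counting of zeros in Lemma \ref{lem:map} is of the kind used by Krichever \cite{krichever}. To our knowledge, the connection of these objects with optimal stopping is new, as are the solutions obtained from it.

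Section \ref{sec:def} collects definitions and two lemmas, and Section \ref{sec:main} contains the main results. Section \ref{sec:disc} deals with discounted problems, and Section \ref{sec:ex} with examples.

\section{Definitions and preliminary results}\label{sec:def}

We identify $\R^2$ with $\C$, and write $a\cdot b=\operatorname{Re}(\bar ab)$ and $a\wedge b=\operatorname{Im}(\bar ab)=(ia)\cdot b$. The area of a set $E$ is $|E|$. For a real function $U$, the complex derivative of the gradient is
\begin{equation}\label{eq:wirtinger}
\frac{\partial}{\partial x}\nabla U=\frac12\Delta U .
\end{equation}
Inequalities for $\Delta U$ and for the Hessian $\nabla^2U$ are meant in the sense of distributions. The \emph{continuation region} is $C=\{V>g\}$. The first lemma is Dynkin's characterization in our setting.

\begin{lemma}\label{lem:dynkin}
Let $g$ be convex, with Lipschitz constant $L$.

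{\rm(a)} $V$ is convex and Lipschitz, and $g\le V\le g+L^2$. It is the least continuous function $U$ of at most linear growth with $U\ge g$ and $\Delta U\le1$. Moreover $0\le\nabla^2V\le I$, and $\Delta V=1$ in $C$.

{\rm(b)} Let $U\ge g$ be Lipschitz with $\Delta U\le 1$. If $\Delta U=1$ in an open set $O$ and $U=g$ outside $O$, then $U=V$ and the exit time from $O$ is optimal.
\end{lemma}

\begin{proof}
(a) $V$ is a supremum of convex $L$-Lipschitz functions of $x$. The expected payoff of $\tau$ is at most $g(x)+L\sqrt{2\E\tau}-\E\tau/2\le g(x)+L^2$.

By the strong Markov property, $V(x)+r^2/4$ is at least the mean of $V$ on the circle of centre $x$ and radius $r$. Thus $\Delta V\le1$, and convexity gives $0\le\nabla^2V\le I$. If $U$ is as in the statement, then $U(X_t)-t/2$ is a supermartingale, and optional stopping gives $U\ge V$. Finally, replace $V$ in a small disc of $C$ by the solution of $\Delta U=1$ with the same boundary values. The result satisfies $g\le U\le V$ and $\Delta U\le1$, so it equals $V$.

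(b) Let $\tau$ be the exit time, and $L'$ the Lipschitz constant of $U$. Then
\[
\tfrac12\E_x(\tau\wedge t)=\E_xU(X_{\tau\wedge t})-U(x)\le L'\sqrt{2\E_x(\tau\wedge t)} .
\]
Hence $\E_x\tau\le8L'^2$. Letting $t\to\infty$ we get $U(x)=\E_x(g(X_\tau)-\tau/2)\le V(x)$, and (a) gives the opposite inequality.
\end{proof}

In particular $\nabla V$ is Lipschitz, so smooth fit holds everywhere. For the reward \eqref{eq:reward}, the complement of $C$ is the union of the \emph{stopping regions}
\[
S_j=\{x\colon V(x)=\ell_j(x)\}.
\]
They are closed and convex. They are pairwise disjoint because $\nabla V=a_j$ on $S_j$.

The \emph{Moreau envelope} of a convex Lipschitz function $N$ is
\[
\M N(x)=\min_{y}\big(N(y)+\tfrac12|x-y|^2\big).
\]
We use the following standard facts \cite{moreau}. The map $\M$ is a bijection from the convex Lipschitz functions onto the convex Lipschitz functions $U$ with $\nabla^2U\le I$. Its inverse is $N(y)=\sup_x(U(x)-\frac12|x-y|^2)$. If $\partial N$ denotes the subdifferential, then
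\begin{equation}\label{eq:moreau}
q\in\partial N(y)\iff\nabla U(y+q)=q,\qquad\text{and then}\quad U(y+q)=N(y)+\tfrac12|q|^2 .
\end{equation}

We next introduce the objects in which the solution is expressed. A \emph{configuration} for the reward \eqref{eq:reward} consists of:
\begin{itemize}
\item a set $J\subset A$ that contains the indices of all the vertices of $P$. We label $a_1,\dots,a_n$, counterclockwise, its slopes on $\partial P$, and $a_{n+1},\dots,a_{n+h}$ its slopes in $P^\circ$. We put $a_0=a_n$ and $e_k=a_k-a_{k-1}$ for $1\le k\le n$;
\item a domain $\Omega$, obtained by removing $h$ disjoint closed discs of positive radius from the open unit disc. Their boundaries are $\Gamma_{n+1},\dots,\Gamma_{n+h}$;
\item distinct points $\zeta_1,\dots,\zeta_n$ in counterclockwise order on the unit circle. The open arc from $\zeta_k$ to the next point is $\Gamma_k$.
\end{itemize}
Let $\omega_j(\zeta)$ be the harmonic measure of $\Gamma_j$ in $\Omega$, and define
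\[
\p(\zeta)=\sum_{j\in J}a_j\,\omega_j(\zeta).
\]
The configuration is \emph{balanced} if the normal derivative of $\p$ satisfies
\begin{equation}\label{eq:balance}
\int_{\Gamma_j}\frac{\partial\p}{\partial\nu}\,ds=0,\qquad j=n+1,\dots,n+h .
\end{equation}
In this case the two coordinates of $\p=u+iv$ have single-valued harmonic conjugates $u^*,v^*$. With $\p^*=u^*+iv^*$ and a constant $y_0\in\C$, we set
\begin{equation}\label{eq:xy}
\y=y_0+i\p^*,\qquad \x=\p+\y,\qquad d\Psi=\y\cdot d\p .
\end{equation}
The function $\x=y_0+(u+iu^*)+i(v+iv^*)$ is holomorphic, and
\begin{equation}\label{eq:xprime}
\x'=2\,\partial\p/\partial\zeta .
\end{equation}
By reflection, $\p$ and $\y$ extend analytically across every $\Gamma_j$. The form $\y\cdot d\p$ is closed by the Cauchy--Riemann equations, and it vanishes along every $\Gamma_j$. Therefore $\Psi$ is well defined up to an additive constant, and is constant on each $\Gamma_j$. Near $\zeta_k$, up to functions that are harmonic in a neighbourhood of $\zeta_k$,
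\begin{equation}\label{eq:local}
\p\equiv-\frac{e_k}{\pi}\arg(1-\zeta/\zeta_k),\qquad \y\equiv\frac{ie_k}{\pi}\log|\zeta-\zeta_k| .
\end{equation}
So as $\zeta\to\zeta_k$ the cluster values of $\p$ fill the segment $[a_{k-1},a_k]$, while $\y$ tends to infinity in the direction $-ie_k$ of its outer normal.

\begin{lemma}\label{lem:map}
In a balanced configuration, $\p$ is an orientation-preserving diffeomorphism from $\Omega$ onto $P^\circ\setminus\{a_{n+1},\dots,a_{n+h}\}$. The restriction of $\y$ to each $\Gamma_j$ is a regular analytic curve with non-vanishing curvature.
\end{lemma}

\begin{proof}
Fix a unit vector $e$ and let $f=e\cdot\p$. On the unit circle $f$ is a step function with jumps $e\cdot e_k$. Let $m\ge2$ be the number of non-zero jumps. The differential $d(f+if^*)$ extends by reflection to the Schottky double of $\Omega$, a compact Riemann surface of genus $h$. By \eqref{eq:local} it has exactly $m$ poles, all simple. Hence it has $2h-2+m$ zeros.

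We locate these zeros. Since $f$ is locally constant on the boundary, every critical point of $f^*$ along the boundary is one of them. Each inner circle carries at least two, a maximum and a minimum. The poles cut the unit circle into $m$ arcs. As $P$ is convex, the cyclic sequence of non-zero jumps changes sign exactly twice. So on $m-2$ of the arcs $f^*$ tends to the same infinity at both ends, and has a critical point. This accounts for all the zeros. Consequently they are simple, and none lies in $\Omega$.

As $e$ is arbitrary, the Jacobian of $\p$ does not vanish in $\Omega$. Also, the first and second derivatives of $\p^*$ along $\Gamma_j$ have no common normal vector $e$, which is the assertion about $\y$.

Clearly $\p(\Omega)\subset P^\circ$. Take $q\in P^\circ\setminus\{a_{n+1},\dots,a_{n+h}\}$. By \eqref{eq:local}, the image of $|\zeta|=r$ winds once around $q$ when $r$ is close to $1$. Each inner circle is mapped to a point. The Jacobian has constant sign, so it is positive and $q$ has exactly one preimage. Finally, suppose that $\p(\zeta)=a_j$ with $\zeta\in\Omega$ and $j>n$. Then some points $q\neq a_j$ near $a_j$ would have a preimage near $\zeta$ and another near $\Gamma_j$, which is impossible.
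\end{proof}

We shall also need the Bloch--Wigner dilogarithm $\D(z)=\operatorname{Im}\operatorname{Li}_2(z)+\arg(1-z)\log|z|$. It is continuous on the Riemann sphere, vanishes on the real line, and satisfies (see \cite{zagier})
\begin{equation}\label{eq:dilog}
d\D(z)=\log|z|\,d\arg(1-z)-\log|1-z|\,d\arg z .
\end{equation}

\section{Main results}\label{sec:main}

The argument has three steps. The first is to rewrite Dynkin's characterization in the variable $y=x-\nabla V(x)$. It depends on the identity $\det(I-H)-\det H=1-\operatorname{tr}H$ for $2\times2$ matrices. Put
\[
\hat g(y)=\sup_x\big(g(x)-\tfrac12|x-y|^2\big).
\]
For the reward \eqref{eq:reward} this is
\[
\hat g(y)=\max_{j\in A}(a_j\cdot y+\beta_j),\qquad \beta_j=b_j+\tfrac12|a_j|^2 .
\]

\begin{theorem}\label{teo:dual}
Let $g$ be convex and Lipschitz. Then $V=\M N$, where $N$ is the least convex Lipschitz majorant of $\hat g$ such that $\det\nabla^2N\le1$ in the sense of Alexandrov, that is,
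\begin{equation}\label{eq:MA}
|\partial N(E)|\le|E|\quad\text{for every Borel set }E .
\end{equation}
\end{theorem}

\begin{proof}
Let $N$ be any convex Lipschitz function and $U=\M N$. By the definitions, $U\ge g$ if and only if $N\ge\hat g$. Both $\M$ and its inverse preserve order. By Lemma \ref{lem:dynkin}(a), it is enough to prove that \eqref{eq:MA} is equivalent to $\Delta U\le1$.

The maps $\nabla U$ and $Y(x)=x-\nabla U(x)$ are Lipschitz gradients of convex functions. Such a map takes almost every value at most once, because the conjugate function is differentiable almost everywhere in its domain. For a compact set $K$, the area formula gives
\[
|Y(K)|-|\nabla U(K)|=\int_K\big(\det(I-\nabla^2U)-\det\nabla^2U\big)\,dx=\int_K(1-\Delta U)\,dx .
\]
By \eqref{eq:moreau}, $\partial N(E)=\nabla U(Y^{-1}(E))$. If $\Delta U\le1$, the choice $K=Y^{-1}(E)$ gives \eqref{eq:MA} for compact $E$, and hence for Borel $E$. Conversely, \eqref{eq:MA} gives $|\nabla U(K)|\le|\partial N(Y(K))|\le|Y(K)|$ for every compact $K$, so $\Delta U\le1$.
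\end{proof}

\begin{remark}
Condition \eqref{eq:MA} is invariant under all area-preserving linear maps, although Brownian motion is not. If $X$ has covariance matrix $\Sigma$, a change of variables gives $\beta_j=b_j+\frac12a_j\cdot\Sigma a_j$, the constraint $\det\nabla^2N\le1/\det\Sigma$, and $S_j=\Sigma a_j+\{y\colon N(y)=a_j\cdot y+\beta_j\}$. Thus, if $\det\Sigma$ and the $\beta_j$ are kept fixed, a change of the volatilities and of the correlation only translates each stopping region.
\end{remark}

From now on $g$ is given by \eqref{eq:reward}. The second step is to observe that $\nabla V$ is bounded and harmonic in $C$, with the constant value $a_j$ on $\partial S_j$. This property is conformally invariant. So $\nabla V$ can be written down on a model domain, before $C$ is known. The third step recovers the conformal map from $\nabla V$, by means of \eqref{eq:wirtinger} and $\Delta V=1$. We arrive at the central result.

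\begin{theorem}\label{teo:main}
For every reward \eqref{eq:reward} there is a balanced configuration, with a choice of the additive constants in $\y$ and $\Psi$, such that
\begin{align}
\Psi&=-\beta_j\quad\text{on }\Gamma_j, & j&\in J,\label{eq:system}\\
(\p-a_j)\cdot\y-\Psi&\ge\beta_j\quad\text{in }\Omega, & j&\in A\setminus J.\label{eq:unused}
\end{align}
It is unique up to a conformal automorphism of the unit disc. For this configuration:
\begin{itemize}
\item $\x$ is injective, and the complement of $\x(\Omega)$ is the union of the $S_j$, $j\in J$. The boundary of $S_j$ is $\x(\Gamma_j)$, an analytic curve with non-vanishing curvature. For $j\notin J$, the set $S_j$ has at most one point;
\item the exit time $\tau^*$ from $\x(\Omega)$ is optimal, and in $\Omega$
\begin{equation}\label{eq:value}
V(\x)=\p\cdot\x-\tfrac12|\p|^2-\Psi,\qquad\nabla V(\x)=\p;
\end{equation}
\item starting from $x=\x(\zeta)$, action $j$ is taken with probability $\omega_j(\zeta)$, and
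\begin{equation}\label{eq:time}
\E_x\tau^*=2\Big(V(x)-\sum_{j\in J}\omega_j(\zeta)\ell_j(x)\Big).
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
The theorem gives a procedure to solve the problem. (i) Choose the set $J$ of actions to be used. (ii) Solve \eqref{eq:balance} and \eqref{eq:system}. These are $n+3h$ real equations, for the $n+3h-3$ moduli of the configuration and three additive constants. (iii) Check \eqref{eq:unused} for the discarded actions, if there are any. Exactly one $J$ succeeds. Neither the injectivity of $\x$ nor the inequalities $V\ge\ell_j$, $j\in J$, have to be verified.

Since $|X_t|^2-2t$ is a martingale, the procedure also solves the problems with reward $\max_j(b_j-\kappa|x-z_j|^2)$, $\kappa>0$: add $\kappa|x|^2$ to the reward and $2\kappa$ to the cost. Rewards of this form approximate any continuous function uniformly on compact sets.
\end{remark}

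\begin{proof}
We first show that any solution of the system has the listed properties. Then we prove existence and uniqueness.

\emph{Step 1: a convex function on $P^\circ$.} By Lemma \ref{lem:map} we can define $\psi=\Psi\circ\p^{-1}$, and $\nabla\psi(\p)=\y$ by \eqref{eq:xy}. The Jacobian of $\p$ is positive, so $\x'\ne0$ by \eqref{eq:xprime}. Locally, then, $\p$ is a function of $\x=\p+\nabla\psi(\p)$. Its derivative is the symmetric matrix $(I+\nabla^2\psi)^{-1}$. This matrix has positive determinant, and has trace $1$ by \eqref{eq:xprime}. Its eigenvalues therefore lie in $(0,1)$, and $\nabla^2\psi$ is positive definite.

If $\p(\zeta)\to a_j$ with $j>n$, then $\zeta$ approaches $\Gamma_j$. Hence $\psi$ extends continuously to $P^\circ$. It is convex on the segments that avoid these finitely many points, and by continuity it is convex on $P^\circ$.

\emph{Step 2: its conjugate.} Define
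\[
N(y)=\sup_{q\in P^\circ}\big(q\cdot y-\psi(q)\big).
\]
This function is convex and Lipschitz, with subgradients in $P$. Its conjugate $N^*$ equals $\psi$ on $P^\circ$, and $q\in\partial N(y)$ if and only if $y\in\partial N^*(q)$.

Let $q$ lie in an open segment $(a_{k-1},a_k)$, with outer normal $\nu$. As $t\downarrow0$ we have $\p^{-1}(q-t\nu)\to\zeta_k$, so $\nu\cdot\nabla\psi(q-t\nu)\to+\infty$ by \eqref{eq:local}. By monotonicity of the subdifferential, $\partial N^*(q)$ is empty.

Thus $\partial N(y)$ is a convex subset of $P^\circ\cup\{a_1,\dots,a_n\}$ on which $N^*$ is affine. By Step 1 it is a single point. So $N$ is $C^1$, and the plane is the disjoint union of $\y(\Omega)$ and the closed convex sets $E_j=\{\nabla N=a_j\}$, $j\in J$. In $\Omega$ we have
\begin{equation}\label{eq:N}
\nabla N(\y)=\p,\qquad N(\y)=\p\cdot\y-\Psi .
\end{equation}
In particular $\y$ is injective. By continuity \eqref{eq:N} holds on $\Gamma_j$ too. As $|\y|\to\infty$ at the points $\zeta_k$, it follows that $\partial E_j=\y(\Gamma_j)$. From \eqref{eq:system} and \eqref{eq:N} we get, for $j\in J$,
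\begin{equation}\label{eq:support}
N(y)\ge a_j\cdot y+\beta_j\ \text{ for all }y,\qquad\text{with equality exactly on }E_j .
\end{equation}

Now take $j\notin J$. The function $N(y)-a_j\cdot y$ is bounded below, by \eqref{eq:support} and $a_j\in P$. It is affine and non-constant on each $E_l$, so its infimum over $E_l$ equals its infimum over $\partial E_l$. By \eqref{eq:unused} and \eqref{eq:N} it is at least $\beta_j$ on the closure of $\y(\Omega)$, and therefore everywhere. We have proved that $N\ge\hat g$.

\emph{Step 3: optimality.} Let $U=\M N$, so that $U\ge g$. The map $y\mapsto y+\nabla N(y)$ is a homeomorphism of the plane and sends $\y$ to $\x$. Hence $\x$ is injective, and the complement of $\x(\Omega)$ is the union of the sets $a_j+E_j$.

By \eqref{eq:moreau}, \eqref{eq:N} and \eqref{eq:support}, the function $U$ satisfies \eqref{eq:value}, and $U=\ell_j$ on $a_j+E_j$. By \eqref{eq:wirtinger} and \eqref{eq:xprime}, $\Delta U=1$ in $\x(\Omega)$. Since $\nabla U$ is Lipschitz and $\Delta U=0$ almost everywhere on the other sets, $\Delta U\le1$. Lemma \ref{lem:dynkin}(b) shows that $U=V$ and that $\tau^*$ is optimal. It follows that $S_j=a_j+E_j$ for $j\in J$. For $j\notin J$, the set $S_j\subset\{\nabla V=a_j\}$ has at most one point, because $\p$ is injective. The regularity of $\partial S_j$ is in Lemma \ref{lem:map}.

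The probabilities of the actions follow from the conformal invariance of harmonic measure. Let $a$ be the slope of the action taken. Applying the same rule to the Brownian motion $r^{-1}B_{r^2t}$ gives the expected payoff
\[
\sum_{j\in J}\omega_j(\zeta)\ell_j(x)+r\E(a\cdot B_{\tau^*})-\tfrac12r^2\E\tau^* .
\]
This is maximal at $r=1$, where it equals $V(x)$. Hence $\E(a\cdot B_{\tau^*})=\E\tau^*$, and \eqref{eq:time} follows.

\emph{Step 4: existence.} We now start from $V$. Let $J$ be the set of $j$ for which $S_j$ has more than one point. We need three facts.

First, $J$ contains every vertex. Suppose that $g=\ell_j$ on a closed disc of centre $x_0\in C$ and radius $r$. In the part of $C$ inside the disc, $V-\ell_j-|x-x_0|^2/4$ is harmonic. It is positive at $x_0$ and negative on $\partial C$, so it is positive somewhere on the circle. By Lemma \ref{lem:dynkin}(a), $r<2L$. When $a_j$ is a vertex, $\{g=\ell_j\}$ contains arbitrarily large discs, and therefore so does $S_j$.

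Second, as $V-g$ is bounded, the recession cone of a non-empty $S_j$ is $\{e\colon\max_l a_l\cdot e\le a_j\cdot e\}$. This is the normal cone of $P$ at $a_j$. So $S_j$ contains no line, and is unbounded exactly when $a_j\in\partial P$. The unbounded regions appear at infinity in the cyclic order of their slopes along $\partial P$. Indeed, each contains a ray whose direction lies in the relative interior of its normal cone, and parallel rays are ordered by the monotonicity of $\nabla V$.

Third, $S_j$ has interior points for $j\in J$. Otherwise it is a segment or a ray. Near an endpoint $\Delta V=1$ almost everywhere, so $V$ is analytic there. Then $V-\ell_j$ would vanish beyond the endpoint.

It follows that, on the Riemann sphere, the closures of the unbounded regions $S_1,\dots,S_n$ are closed Jordan domains that meet only at $\infty$. Their complement is a simply connected domain with locally connected boundary, and no finite boundary point is a cut point. By Carath\'eodory's theorem \cite[Chapter 2]{pommerenke}, its Riemann map extends continuously to the closed disc and maps $n$ open arcs homeomorphically onto $\partial S_1,\dots,\partial S_n$, in this order. The preimage of $\infty$ contains no arc, so it consists of $n$ points.

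Now remove also the bounded regions, and let $O=\C\setminus\bigcup_{j\in J}S_j$. Koebe's theorem \cite[Chapter 15]{conway} states that a finitely connected domain is conformally equivalent to a circle domain, uniquely up to M\"obius maps. It provides a configuration and a conformal map $\x\colon\Omega\to O$ that takes each $\Gamma_j$ homeomorphically onto $\partial S_j$.

The set $O\setminus C$ is finite, so $\Delta V=1$ in $O$. Then $\nabla V(\x)$ is bounded and harmonic, with the value $a_j$ on $\Gamma_j$, and hence equals $\p$. By \eqref{eq:wirtinger}, $\x'=2\,\partial\p/\partial\zeta$. This means that $d(\x-\p)=i\,d\p^*$. So $\p^*$ is single-valued, the configuration is balanced, and $\x$ has the form \eqref{eq:xy}.

The function $\Psi=\p\cdot\x-\frac12|\p|^2-V(\x)$ satisfies $d\Psi=\y\cdot d\p$, and equals $-\beta_j$ on $\Gamma_j$. With $N=\M^{-1}V$, formula \eqref{eq:moreau} gives $\p\cdot\y-\Psi=N(\y)\ge\hat g(\y)$, which implies \eqref{eq:unused}.

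\emph{Step 5: uniqueness.} By Step 3, every solution has the set $J$ of Step 4, and its map $\x$ is conformal onto $O$ and takes $\Gamma_j$ to $\partial S_j$. The uniqueness in Koebe's theorem completes the proof.
\end{proof}

When the slopes are in convex position, no action is discarded and $\Omega$ has no holes. The system and the boundaries are then elementary. It is convenient to replace the disc by the upper half-plane.

\begin{theorem}\label{teo:convex}
Suppose that the slopes are the vertices $a_1,\dots,a_n$ of $P$. Then the equations
\begin{equation}\label{eq:log}
e_k\cdot y_0+\frac1\pi\sum_{j\ne k}(e_j\wedge e_k)\log|t_j-t_k|=\beta_{k-1}-\beta_k,\qquad k=1,\dots,n,
\end{equation}
where $\beta_0=\beta_n$, have a solution $y_0\in\C$, $t_1<\dots<t_n$. The points $t_k$ are unique up to an automorphism of the upper half-plane, and they determine $y_0$. The continuation region is the image of the upper half-plane under
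\[
\x(\zeta)=y_0+a_n+\frac i\pi\sum_{k=1}^ne_k\log(\zeta-t_k).
\]
Let $\pi\omega_k(\zeta)$ be the angle under which $(t_k,t_{k+1})$ is seen from $\zeta$, for $k<n$, and let $\omega_n=1-\sum_{k<n}\omega_k$. Then
\begin{equation}\label{eq:closed}
V(\x)=\sum_{k}\omega_k\Big(\ell_k(\x)+\tfrac12|a_k-\p|^2\Big)+\frac1{\pi^2}\sum_{j<k}(e_j\wedge e_k)\,\D\Big(\frac{\zeta-t_j}{t_k-t_j}\Big).
\end{equation}
\end{theorem}

\begin{proof}
Here $J=A$ and $h=0$, so \eqref{eq:balance} and \eqref{eq:unused} are void. With $\theta_k=\arg(\zeta-t_k)\in(0,\pi)$,
\begin{equation}\label{eq:halfplane}
\p=a_n-\frac1\pi\sum_ke_k\theta_k,\qquad\y=y_0+\frac i\pi\sum_ke_k\log|\zeta-t_k| .
\end{equation}
By \eqref{eq:dilog},
\[
\log|\zeta-t_j|\,d\theta_k-\log|\zeta-t_k|\,d\theta_j=d\D\Big(\frac{\zeta-t_j}{t_k-t_j}\Big)+\log|t_j-t_k|\,(d\theta_k-d\theta_j).
\]
Call $\gamma_k$ the left-hand side of \eqref{eq:log}, and $W$ the last term of \eqref{eq:closed}. Multiplying the identity above by $e_j\wedge e_k$ and summing over $j<k$, we obtain
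\[
\y\cdot d\p=-\frac1\pi\sum_k\gamma_k\,d\theta_k-dW .
\]
As $W$ vanishes on the real line, $\Psi$ increases by $\gamma_k$ when $\zeta$ passes $t_k$ from left to right. So \eqref{eq:system} holds, for a suitable additive constant, if and only if \eqref{eq:log} does. In that case $\Psi=-\sum_k\beta_k\omega_k-W$, and \eqref{eq:value} becomes \eqref{eq:closed}.
\end{proof}

\subsection{On slopes in a lattice}

If the slopes lie in a lattice, for instance if they are rational, the solution is encoded in one polynomial. Let $F(z,w)$ be an irreducible Laurent polynomial. Its \emph{amoeba} is the image of the curve $F=0$ in $(\C\setminus\{0\})^2$ under $(\log|z|,\log|w|)$. Its \emph{Ronkin function} is
\[
R_F(u,v)=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}\log\big|F(e^{u+i\theta},e^{v+i\varphi})\big|\,d\theta\,d\varphi .
\]
We use the following facts from Passare and Rullg{\aa}rd \cite{pr}. The function $R_F$ is convex, and the closure of its set of subgradients is the Newton polygon of $F$. On each component of the complement of the amoeba, $R_F$ is affine with integer gradient. If this gradient is a vertex of the polygon, the constant term is the logarithm of the modulus of the corresponding coefficient. Finally, suppose that over an open set the curve consists of finitely many disjoint smooth sheets $(e^{u+i\theta_l(u,v)},e^{v+i\varphi_l(u,v)})$. Then
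\begin{equation}\label{eq:ronkin}
\nabla^2R_F=\frac1{2\pi}\sum_l\pm\frac{\partial(\varphi_l,-\theta_l)}{\partial(u,v)},
\end{equation}
with the signs that make each term positive definite. Real curves that are at most two-to-one over their amoeba are the (possibly singular) \emph{Harnack curves} \cite{mr}.

\begin{theorem}\label{teo:amoeba}
Suppose that all the slopes lie in $\Z m_1+\Z m_2$, where $m_1\wedge m_2>0$. Put $\lambda=\pi/(m_1\wedge m_2)$ and $\Lambda y=\lambda(m_1\cdot y,m_2\cdot y)$. There is a real Laurent polynomial $F$, which defines a Harnack curve and has Newton polygon $P$ in the basis $m_1,m_2$, such that
\[
V(x)=\min_y\Big(\frac1\lambda R_F(\Lambda y)+\frac12|x-y|^2\Big).
\]
The sets $\Lambda(S_j-a_j)$, $j\in J$, are the closures of the components of the complement of the amoeba of $F$. If $j\in J$ and $a_j=sm_1+tm_2$, then
\begin{equation}\label{eq:algebraic}
F\big((-1)^te^{\lambda m_1\cdot(x-a_j)},\,(-1)^se^{\lambda m_2\cdot(x-a_j)}\big)=0\qquad\text{for }x\in\partial S_j .
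\end{equation}
\end{theorem}

\begin{proof}
Take the configuration of Theorem \ref{teo:main}, and write $\p=s(\zeta)m_1+t(\zeta)m_2$. By \eqref{eq:xy}, the function $m\wedge\p$ is a harmonic conjugate of $m\cdot\y$ for every vector $m$. Hence
\begin{equation}\label{eq:zw}
z=\exp(\lambda m_1\cdot\y+i\pi t),\qquad w=\exp(\lambda m_2\cdot\y-i\pi s)
\end{equation}
are holomorphic in $\Omega$. They are real on every $\Gamma_j$. By \eqref{eq:local}, near $\zeta_k$ their moduli are comparable to integer powers of $|\zeta-\zeta_k|$, and the two exponents are not both zero. So $z$ and $w$ extend meromorphically to the double of $\Omega$. The image of the double without the points $\zeta_k$ is an irreducible real algebraic curve $F=0$.

The function $\y$ is injective on $\Omega\cup\bigcup_j\Gamma_j$, by Steps 2 and 4 above. So the curve is at most two-to-one over its amoeba, which is the closure of $\Lambda\y(\Omega)$. This proves the assertion on the components, and \eqref{eq:zw} gives \eqref{eq:algebraic}.

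Over $\Lambda\y(\Omega)$ the curve has two sheets, namely \eqref{eq:zw} and its complex conjugate. They meet only at the finitely many points where $(s,t)\in\Z^2$. By \eqref{eq:N}, the convex function $\lambda N\circ\Lambda^{-1}$ has gradient $(s,t)$ on $\Lambda\y(\Omega)$. Away from those points, \eqref{eq:ronkin} shows that it has the same Hessian as $R_F$. So the two functions differ by an affine function on the amoeba.

Both functions are affine on each set $\Lambda E_j$, whose boundary is curved. Hence the difference is the same affine function in the whole plane, and its gradient is an integer vector. Multiplying $F$ by a monomial and a positive constant, we get $\lambda N=R_F\circ\Lambda$. This also identifies the Newton polygon.
\end{proof}

\section{On discounted problems}\label{sec:disc}

The solutions above also describe discounted problems, near a point where three or more payoffs tie. Let $Z$ be a planar diffusion with bounded Lipschitz drift and dispersion matrix $\sigma$. Let $G=\max_jG_j$, where the finitely many functions $G_j$ are $C^2$ and bounded together with their first two derivatives, and $\inf G>0$. Define
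\[
V_\alpha(z)=\sup_\tau\E_z\big(e^{-\alpha\tau}G(Z_\tau)\big).
\]
Suppose that $G_j(z_0)=\gamma$ for all $j$, that $\sigma_0=\sigma(z_0)$ is invertible, and that the vectors $a_j=\sigma_0^\top\nabla G_j(z_0)$ are distinct and not collinear. Let $V$, $C$ and $S_j$ refer to the reward $g(x)=\max_ja_j\cdot x$.

\begin{theorem}
Put $\eps=1/(2\alpha\gamma)$. As $\alpha\to\infty$,
\[
V_\alpha(z_0+\eps\sigma_0x)=\gamma+\eps V(x)+o(\eps),
\]
locally uniformly in $x$. If $K$ is a compact subset of $C$, then $z_0+\eps\sigma_0K\subset\{V_\alpha>G\}$ for large $\alpha$. If $K$ is a compact subset of the interior of some $S_j$, then $z_0+\eps\sigma_0K\subset\{V_\alpha=G\}$ for large $\alpha$.
\end{theorem}

\begin{proof}
Let $X^\eps_t=\eps^{-1}\sigma_0^{-1}(Z_{\eps^2t}-z_0)$ and $\rho=\alpha\eps^2$. Let $g_\eps(x)=\eps^{-1}(G(z_0+\eps\sigma_0x)-\gamma)$, and define $v_\eps$ from $V_\alpha$ in the same way. Then
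\[
v_\eps(x)=\sup_\tau\Big(\E_x\big(e^{-\rho\tau}g_\eps(X^\eps_\tau)\big)-\tfrac12I_\tau\Big),\qquad I_\tau=\E_x\int_0^\tau e^{-\rho t}dt .
\]
The functions $g_\eps$ are uniformly Lipschitz and converge to $g$ locally uniformly. The process $X^\eps$ has drift $O(\eps)$ and bounded dispersion. So, for some constant $k_0$, the payoff of $\tau$ exceeds $g_\eps(x)$ by at most
\[
k_0\big(\sqrt{I_\tau}+\eps I_\tau\big)-\big(\tfrac12+\rho g_\eps(x)\big)I_\tau .
\]
Here $\frac12+\rho g_\eps\ge\inf G/(2\gamma)>0$. Hence there is $k_1$ such that, for small $\eps$ and all $x$, we have $v_\eps-g_\eps\le k_1$, and $I_\tau\le k_1$ for the optimal time $\tau$.

Replacing $\tau$ by $\min(\tau,T)$ then loses at most $k_1e^{-\rho T}\P_x(\tau>T)\le k_1^2/T$. A bound of the same form holds for $V$. For fixed $T$, the values of the problems with horizon $T$ converge locally uniformly, because $\E\sup_{t\le T}|X_t^\eps-x-B_t|^2\to0$ when $B$ drives the equation of $X^\eps$. Thus $v_\eps\to V$ locally uniformly. This also gives the assertion on $C$.

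Now let $K$ lie in the interior of $S_j$. Choose $r>0$ such that the closed $r$-neighbourhood $K_r$ of $K$ is contained in $S_j$. On $K_r$ we have $\ell_j>\ell_l$ for $l\ne j$. So, for small $\eps$, the function $g_\eps$ is $C^2$ on $K_r$ with Hessian $O(\eps)$, and $v_\eps-g_\eps\le r^2/8$ there.

For $x_0\in K$ put $\phi(x)=g_\eps(x)+|x-x_0|^2/8$. If $\mathcal L$ is the generator of $X^\eps$, then $(\mathcal L-\rho)\phi\to1/4$ uniformly in $x\in K_r$ and $x_0\in K$. Let $\tau$ be the first time at which $X^\eps$ is in $\{v_\eps=g_\eps\}$ or at distance $r$ from $x_0$. At that time $v_\eps\le\phi$. By Dynkin's formula, for small $\eps$,
\[
v_\eps(x_0)=\E_{x_0}\big(e^{-\rho\tau}v_\eps(X^\eps_\tau)\big)-\tfrac12I_\tau\le\E_{x_0}\big(e^{-\rho\tau}\phi(X^\eps_\tau)\big)-\tfrac12I_\tau\le\phi(x_0)=g_\eps(x_0).\qedhere
\]
\end{proof}

\section{Examples}\label{sec:ex}

We solve all problems with three actions, and a problem with five actions that can have a bounded stopping region. We then deduce two sharp inequalities.

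\subsection{Three actions}\label{sec:three}

For $n=3$ we have $e_{k-1}\wedge e_k=2|P|$, with indices modulo $3$. Put
\[
r_k(y)=\exp\Big(\frac{\pi}{2|P|}(a_k\cdot y+\beta_k)\Big).
\]
By \eqref{eq:log} and \eqref{eq:halfplane},
\[
\frac{r_k(\y)}{r_{k-1}(\y)}=\frac{|\zeta-t_{k-1}|\,|t_k-t_{k+1}|}{|\zeta-t_{k+1}|\,|t_k-t_{k-1}|}.
\]
The three points $t_k$ can be chosen freely. Take $t_1=0$ and $t_2=1$, and let $t_3\to\infty$. Then $r_1:r_2:r_3=1:|\zeta|:|\zeta-1|$.

So $\y(\Omega)$ is the set where $r_1,r_2,r_3$ are the sides of a non-degenerate triangle. Starting from $\x(\zeta)$, the probability of action $k$ is the angle opposite to the side $r_k$, divided by $\pi$. Moreover $E_k=\{r_k\ge\sum_{j\ne k}r_j\}$, and $S_k=a_k+E_k$ reads
\[
S_k=\Big\{x\colon\sum_{j\ne k}\exp\Big(\frac{\pi}{2|P|}\big(\ell_j(x)-\ell_k(x)+\tfrac12|a_j-a_k|^2\big)\Big)\le1\Big\}.
\]
Replacing $g$ by $g/(2c)$ gives the rule \eqref{eq:three}. For $c=1/2$, formula \eqref{eq:closed} becomes
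\begin{equation}\label{eq:threevalue}
V(\x)=\sum_{k=1}^3\omega_k\Big(\ell_k(\x)+\tfrac12|a_k-\p|^2\Big)+\frac{2|P|}{\pi^2}\D(\zeta).
\end{equation}

\subsection{Parallel search}

In the planar problem of \cite{ktvz}, the coordinates of $X$ are the expected payoffs of two alternatives, and there is an outside option of value zero. Thus $g(x)=\max(x_1,x_2,0)$ and $|P|=1/2$. By \eqref{eq:three}, it is optimal to search until one of the following conditions holds:
\begin{align*}
e^{2\pi cx_1}&\ge e^{\pi/2}+e^{\pi}e^{2\pi cx_2}&&\text{(take the first alternative)},\\
e^{2\pi cx_2}&\ge e^{\pi/2}+e^{\pi}e^{2\pi cx_1}&&\text{(take the second alternative)},\\
e^{-\pi/2}&\ge e^{2\pi cx_1}+e^{2\pi cx_2}&&\text{(take the outside option)}.
\end{align*}
The asymptotes $x_k=\pm1/(4c)$ and $|x_1-x_2|=1/(2c)$ are the thresholds of the three problems with two actions.

\subsection{A bounded stopping region}\label{sec:five}

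Consider $g(x)=\max(|x_1|,|x_2|,b)$ and $c=1/2$. Theorem \ref{teo:amoeba} applies with the lattice $\Z^2$ and $\lambda=\pi$. The polynomial $F$ is a combination of $1$, $z^{\pm1}$ and $w^{\pm1}$. Since $\beta_j=1/2$ at the four vertices, their coefficients have modulus $e^{\pi/2}$.

On the arcs of the slopes $(\pm1,0)$ we have $z>0>w$, by \eqref{eq:zw}. At each end of these arcs two vertex terms of $F$ dominate and must cancel. So the four coefficients have the same sign, and we can take
\[
F(z,w)=e^{\pi/2}\big(\kappa-z-z^{-1}-w-w^{-1}\big).
\]
Where $\p=0$, both $z$ and $w$ are positive, so $\kappa\ge4$. By symmetry,
\[
V(0)=N(0)=\frac12+\frac{m(\kappa)}{\pi},\qquad m(\kappa)=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}\log(\kappa-2\cos\theta-2\cos\varphi)\,d\theta\,d\varphi .
\]
The function $m$ is strictly increasing, and $m(4)=4\mathbf G/\pi$, where $\mathbf G=0.91596\ldots$ is Catalan's constant. Put $b_*=1/2+4\mathbf G/\pi^2\simeq0.8712$.

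The constant action belongs to $J$ exactly when the amoeba has a hole, that is, when $\kappa>4$. In that case $b=V(0)>b_*$. If $\kappa=4$, then $b\le V(0)=b_*$. Hence $\kappa=4$ for $b\le b_*$, while for $b>b_*$ the number $\kappa$ is the root of
\[
m(\kappa)=\pi\big(b-\tfrac12\big).
\]
By \eqref{eq:algebraic}, the payoff $x_1$ is taken in the region
\[
x_1>1,\qquad\cosh\pi(x_1-1)-\cosh\pi x_2\ge\kappa/2,
\]
and the other three unbounded regions are its rotations. For $b>b_*$, the payoff $b$ is taken in the bounded region
\[
\cosh\pi x_1+\cosh\pi x_2\le\kappa/2 .
\]

\subsection{Sharp inequalities of Wald type}

Let $g$ be non-negative and positively homogeneous. By Brownian scaling, the best constant in $\E g(B_\tau)\le K\sqrt{\E\tau}$ satisfies $V(0)=\sup_{t>0}(K\sqrt t-t/2)=K^2/2$, and $\tau^*$ attains it. For inequalities of this kind on the line, see Graversen and Peskir \cite{gp}.

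Let $B^1,B^2,B^3$ be independent standard Brownian motions. Section \ref{sec:five} with $b=0$ gives the sharp inequality
\[
\E\max\big(|B^1_\tau|,|B^2_\tau|\big)\le\sqrt{1+\frac{8\mathbf G}{\pi^2}}\;\sqrt{\E\tau},
\]
with constant $\simeq1.3200$.

For the maximum of $B^1,B^2,B^3$ we subtract their average, which is a martingale. What remains is a planar problem, whose slopes form an equilateral triangle with $|a_k|^2=2/3$ and $|P|=\sqrt3/2$. The larger filtration does not change the value, because $V(X_t)-t/2$ is still a supermartingale. The origin corresponds to $\zeta=e^{i\pi/3}$, and \eqref{eq:threevalue} gives the sharp inequality
\[
\E\max\big(B^1_\tau,B^2_\tau,B^3_\tau\big)\le\bigg(\frac23+\frac{2\sqrt3}{\pi^2}\sum_{k\ge1}\frac{\sin(k\pi/3)}{k^2}\bigg)^{1/2}\sqrt{\E\tau},
\]
with constant $\simeq1.0114$.

\begin{thebibliography}{99}

\bibitem{adpz}
K. Astala, E. Duse, I. Prause, and X. Zhong, \emph{Dimer models and conformal structures}, arXiv:2004.02616.

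\bibitem{bsv}
F. Branco, M. Sun, and J.M. Villas-Boas, \emph{Optimal search for product information}, Management Sci. 58 (2012), pp. 2037--2056.

\bibitem{ccms}
S. Christensen, F. Crocce, E. Mordecki, and P. Salminen, \emph{On optimal stopping of multidimensional diffusions}, Stochastic Process. Appl. 129 (2019), pp. 2561--2581.

\bibitem{ci}
S. Christensen and A. Irle, \emph{A harmonic function technique for the optimal stopping of diffusions}, Stochastics 83 (2011), pp. 347--363.

\bibitem{cs}
S. Christensen and P. Salminen, \emph{Riesz representation and optimal stopping with two case studies}, arXiv:1309.2469.

\bibitem{conway}
J.B. Conway, \emph{Functions of one complex variable II}, Springer, New York, 1995.

\bibitem{cm}
F. Crocce and E. Mordecki, \emph{Explicit solutions in one-sided optimal stopping problems for one-dimensional diffusions}, Stochastics 86 (2014), pp. 491--509.

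\bibitem{cm2}
F. Crocce and E. Mordecki, \emph{An algorithm to solve optimal stopping problems for one-dimensional diffusions}, arXiv:1909.10257.

\bibitem{dk}
S. Dayanik and I. Karatzas, \emph{On the optimal stopping problem for one-dimensional diffusions}, Stochastic Process. Appl. 107 (2003), pp. 173--212.

\bibitem{dynkin}
E.B. Dynkin, \emph{Optimal choice of the stopping moment of a Markov process}, Dokl. Akad. Nauk SSSR 150 (1963), pp. 238--240.

\bibitem{epz}
P.A. Ernst, G. Peskir, and Q. Zhou, \emph{Optimal real-time detection of a drifting Brownian coordinate}, Ann. Appl. Probab. 30 (2020), pp. 1032--1065.

\bibitem{gp}
S.E. Graversen and G. Peskir, \emph{On Wald-type optimal stopping for Brownian motion}, J. Appl. Probab. 34 (1997), pp. 66--73.

\bibitem{ho}
Y. Hu and B. {\O}ksendal, \emph{Optimal time to invest when the price processes are geometric Brownian motions}, Finance Stoch. 2 (1998), pp. 295--310.

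\bibitem{jorgens}
K. J\"orgens, \emph{\"Uber die L\"osungen der Differentialgleichung $rt-s^2=1$}, Math. Ann. 127 (1954), pp. 130--134.

\bibitem{ktvz}
T.T. Ke, W. Tang, J.M. Villas-Boas, and Y.P. Zhang, \emph{Parallel search for information in continuous time---optimal stopping and geometry of the PDE}, Appl. Math. Optim. 85 (2022).

\bibitem{ko}
R. Kenyon and A. Okounkov, \emph{Planar dimers and Harnack curves}, Duke Math. J. 131 (2006), pp. 499--524.

\bibitem{kos}
R. Kenyon, A. Okounkov, and S. Sheffield, \emph{Dimers and amoebae}, Ann. of Math. 163 (2006), pp. 1019--1056.

\bibitem{krichever}
I. Krichever, \emph{Amoebas, Ronkin function and Monge--Amp\`ere measures of algebraic curves with marked points}, arXiv:1310.8472.

\bibitem{lewy}
H. Lewy, \emph{A priori limitations for solutions of Monge--Amp\`ere equations II}, Trans. Amer. Math. Soc. 41 (1937), pp. 365--374.

\bibitem{mr}
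G. Mikhalkin and H. Rullg{\aa}rd, \emph{Amoebas of maximal area}, Internat. Math. Res. Notices (2001), pp. 441--451.

\bibitem{moreau}
J.J. Moreau, \emph{Proximit\'e et dualit\'e dans un espace hilbertien}, Bull. Soc. Math. France 93 (1965), pp. 273--299.

\bibitem{pr}
M. Passare and H. Rullg{\aa}rd, \emph{Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope}, Duke Math. J. 121 (2004), pp. 481--507.

\bibitem{pommerenke}
C. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, Berlin, 1992.

\bibitem{richardson}
S. Richardson, \emph{Hele Shaw flows with a free boundary produced by the injection of fluid into a narrow channel}, J. Fluid Mech. 56 (1972), pp. 609--618.

\bibitem{salminen}
P. Salminen, \emph{Optimal stopping of one-dimensional diffusions}, Math. Nachr. 124 (1985), pp. 85--101.

\bibitem{ss}
T. Sheil-Small, \emph{On the Fourier series of a step function}, Michigan Math. J. 36 (1989), pp. 459--475.

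\bibitem{zagier}
D. Zagier, \emph{The dilogarithm function}, in Frontiers in number theory, physics, and geometry II, Springer, Berlin, 2007, pp. 3--65.

\end{thebibliography}
\end{document}
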